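\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathrm H}
\newcommand{\II}{\mathrm I}
\newcommand{\G}{\mathcal G}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Smooth Weyl sums]{From mean values to minor arc estimates\\ for smooth Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for large $k$, the smooth Weyl sum of degree $k$ and length $P$ is $O(P^{1-1/(7.69k)})$ on the classical minor arcs. Consequently, for every real $\alpha$ and all large $N$, some natural number $n\le N$ satisfies $\|\alpha n^k\|\le N^{-1/(7.69k)}$. The best denominator previously reported in the latter problem is $10.7961k$. The new ingredient is an entropy argument that converts a mean value estimate of order $s$ into a pointwise saving of $0.822/s$ in the exponent.
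\end{abstract}
\maketitle

\section{Introduction}
When the degree is large, Weyl sums over integers without large prime factors satisfy minor arc bounds much stronger than any known for unrestricted sums. This accounts for their use in Waring's problem and in Diophantine approximation. Write $\mathscr A(P,R)$ for the set of integers in $[1,P]$ with no prime factor exceeding $R$, put $e(z)=\mathrm e^{2\pi\mathrm iz}$, and let
\[
f(\alpha;P,R)=\sum_{x\in\mathscr A(P,R)}e(\alpha x^k).
\]
Let $\mathfrak M(Q)$ consist of the real $\alpha$ for which $|q\alpha-a|\le QP^{-k}$ for some coprime integers $a,q$ with $1\le q\le Q$. We denote its complement by $\mathfrak m(Q)$, so that the classical minor arcs are $\mathfrak n=\mathfrak m(P)$.

Building on work of Vaughan \cite{V89} and Wooley \cite{W95}, Br\"udern and Wooley \cite{BW} proved that $f(\alpha;P,R)\ll P^{1-\rho}$ on $\mathfrak n$, with $\rho^{-1}=k(\log k+8.02113)$, when $k\ge6$ and $R$ is at most a small power of $P$. They obtained the same exponent for the least fractional part of $\alpha n^k$. The proof by Chow and Dietmann \cite{CD} that $G(k)\ll k$ has since made it possible to remove the logarithm. Davidson \cite{D} obtained pointwise savings of order $1/k$ for sums over special dense sets of smooth numbers, and reached $\rho^{-1}=12.04k$ for fractional parts when $k$ is large. In \cite[\S11]{D} he reports that Wooley has achieved $\rho^{-1}=10.7961k$ in that problem for $k\ge135$. We have not seen Wooley's manuscript, and we know of no stronger result.

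\begin{theorem}\label{t1}
Let $k$ be sufficiently large, and put $\rho(k)^{-1}=7.69k$. There exists $\eta=\eta(k)>0$ such that, uniformly for $2\le R\le P^\eta$,
\[
\sup_{\alpha\in\mathfrak n}|f(\alpha;P,R)|\ll P^{1-\rho(k)}.
\]
\end{theorem}

The same exponent is available for fractional parts. As usual, $\|\theta\|$ is the distance from $\theta$ to the nearest integer.

\begin{theorem}\label{t2}
Let $k$ be sufficiently large, and let $N$ be large in terms of $k$. Then every real number $\alpha$ satisfies
\[
\min_{1\le n\le N}\|\alpha n^k\|\le N^{-\rho(k)}.
\]
\end{theorem}

We derive both results from a general principle. Put $U_s(P,R)=\int_0^1|f(\alpha;P,R)|^s\dd\alpha$. Call $\Delta\ge0$ \emph{admissible} for $s$ if, for each $\eps>0$, there is $\eta>0$ such that $U_s(P,R)\ll P^{s-k+\Delta+\eps}$ for $2\le R\le P^\eta$.

\begin{theorem}\label{t3}
Let $k$ be sufficiently large. Suppose that $s$ is even, that $2k\le s\le7k$, and that $1/k$ is admissible for $s$. There exists $\eta=\eta(k)>0$ such that, uniformly for $2\le R\le P^\eta$,
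\[
\sup_{\alpha\in\mathfrak m(P^{5/6})}|f(\alpha;P,R)|\ll P^{1-0.822/s}.
\]
\end{theorem}

For comparison, the method of \cite[Theorem 3.3]{BW} turns the same hypothesis into a denominator of about $s+4.514k$, whereas Theorem \ref{t3} gives less than $1.217s$. That method treats large denominators by the bilinear estimate \cite[Lemma 3.2]{BW}, whose saving is at best about $1/(9.03k)$. We do not use this estimate, and Theorem \ref{t1} improves on it for every $\alpha\in\mathfrak n$.

Our results fall short of the natural conjecture. As we show in \S5, no exponent larger than $1/k$ is possible in Theorem \ref{t1}, and one expects every smaller exponent to be valid. We have not proved this. Even the conjectured mean value estimate at $s=2k$ would yield only $\rho^{-1}=2.44k$ through Theorem \ref{t3}. Also, the lower bound required for $k$ is effective but very large, and we claim nothing for small $k$.

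The proof runs as follows. If $|f(\alpha;P,R)|\ge P^{1-\rho}$, then many of the points $\alpha x^k$ fall in arcs on which a short smooth Weyl sum is large. A mean value estimate shows that there are at most about $P^{\rho s}$ such arcs. When $\alpha$ has an approximation with denominator near $P^{k/2}$, the usual spacing argument shows only that about $P^{1/2}$ arcs are occupied. We prove in \S\S3 and 4 that at least $P^{0.8224}$ are. This step is the new part of the paper. Its tools are standard: Shearer's inequality, an entropy count of walks in the spirit of Pl\"unnecke's inequality, and a $2\times2$ determinant.

We claim no novelty for the methods of \S2. The bound for large values on a fibre of $\alpha\mapsto m^k\alpha$ is due to Chow and Dietmann \cite{CD}, and the recursion for moments follows Davidson \cite{D}. Lemma \ref{l22} is an arithmetic version of an argument of Heath-Brown \cite{HB}. Estimates of this kind, originating with Wooley, lead in \cite{DW} to $\limsup G(k)/k\le6.1918$, a constant slightly smaller than that in Theorem \ref{t21}. We give full proofs because we need the whole of $\mathscr A(P,R)$, whereas \cite{CD,D} treat integers with marked prime factors.

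\section{Admissible exponents}
Henceforth $k$ is sufficiently large. In \S\S2 and 3, implicit constants may depend on $k$ and on the arbitrarily small positive number $\eps$. We use the divisor bound freely. We also use the fact that, for $1\le j\le k$, the congruence $x^j\equiv c\pmod q$ has $O(q^\eps)$ solutions coprime to $q$.

\begin{theorem}\label{t21}
There is an even integer $s$, with $2k\le s\le6.321k$, for which $1/k$ is admissible.
\end{theorem}

For $r\ge3/2$, define the non-increasing function
\[
\sigma(r)=\max_{d\in\mathbb Z,\ d\ge2}\frac{\min\{1,d+1-r\}}{d(d+1)}.
\]
One has $(r+2)^{-2}\le\sigma(r)\le1/6$, and any maximising $d$ satisfies $(d+1)/2\le r<d+1$. In the next three lemmata we suppose that $2\le r\le\log^2k$.

\begin{lemma}\label{l22}
Suppose that $m\le X^{r/k}$, $q\mid m^k$, $q>X$ and $(a,q)=1$. Then
\[
\sum_{x\le X,\ (x,m)=1}e(ax^k/q)\ll X^{1-\sigma(r)+1/\sqrt k}.
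\]
\end{lemma}

\begin{proof}
Write $q=X^u$, so that $1<u\le r$. Take $d=1$ if $u\le3/2$, and otherwise let $d$ attain the maximum defining $\sigma(u)$. Put
\[
q_1=\prod_{p\mid m}p^{1+\lfloor v_p(q)/(d+1)\rfloor},\qquad Z=X/q_1.
\]
Then $q\mid q_1^{d+1}$ and $q^{1/(d+1)}\le q_1\le mq^{1/(d+1)}$. In particular $Z\le q_1$. Modulo $1$ we have
\[
\frac{a(x+q_1z)^k}q\equiv\sum_{i=0}^d\theta_i(x)z^i,\qquad\text{where}\quad\theta_i(x)=\binom ki\frac{aq_1^ix^{k-i}}q.
\]
Let $x_0$ run over the reduced residues modulo $q_1$, and let $S(x_0)$ be the part of our sum with $x\equiv x_0\pmod{q_1}$. We have $\theta_d(x_0)=a'x_0^{k-d}/q'$, where $(a',q')=1$, $q'\mid q_1$ and $q'\gg q/q_1^d\ge q_1m^{-d-1}$. Hence each multiple of $1/q'$ is taken, modulo $1$, by $O(X^\eps m^{d+1})$ of the numbers $\theta_d(x_0)$.

If $d=1$, then $S(x_0)\ll\min\{Z,\|\theta_1(x_0)\|^{-1}\}$. The whole sum is therefore $O(X^\eps m^2q_1)=O(X^{3/4+\eps}m^3)$, which suffices.

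Suppose that $d\ge2$, and put $t=d(d+1)$. We claim that
\begin{equation}\label{e21}
\sum_{x_0}|S(x_0)|\ll X^{1+\eps}m^{d+1}(X^{-1}+Z^{-d-1})^{1/t}.
\end{equation}
This proves the lemma, since $Z^{-d-1}\le m^{d+1}X^{u-d-1}$ and $m^{2d+2}\le X^{1/(2\sqrt k)}$. In proving \eqref{e21} we may assume that $Z\ge1$.

Let $T(\boldsymbol\theta)$ be the maximum of $|\sum_{z\in I}e(\theta_1z+\dots+\theta_dz^d)|$ over intervals $I\subseteq[-Z,Z]$. Then $|S(x_0)|\le T(\boldsymbol\theta(x_0+q_1y))$ for every integer $y$ with $0\le y<Z$. Vinogradov's mean value theorem \cite{BDG,W19} and completion give $\int_{[0,1)^d}T^t\ll Z^{t/2+\eps}$. Divide $[0,1)^d$ into equal boxes with sides of length $1/\lceil Z^i\rceil$ $(1\le i\le d)$. By partial summation, $T$ varies by at most a constant factor on each box. The suprema of $T^t$ on the boxes therefore have sum $O(Z^{t+\eps})$.

Modulo $1$ one has
\[
\theta_d(x_0+q_1y)\equiv\theta_d(x_0),\qquad\theta_{d-1}(x_0+q_1y)\equiv\theta_{d-1}(x_0)+dy\,\theta_d(x_0).
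\]
Let $\lambda(x_0)\ge1$ count the integers $y\in[0,Z)$ with $\|dy\,\theta_d(x_0)\|\le1/Z$. A given box contains $\boldsymbol\theta(x_0+q_1y)$ for $O(X^\eps m^{d+1}(1+q_1Z^{-d}))$ values of $x_0$, and for at most $\lambda(x_0)$ values of $y$ for each of them. Thus
\[
Z\sum_{x_0}\lambda(x_0)^{-1}|S(x_0)|^t\ll X^\eps m^{d+1}(1+q_1Z^{-d})Z^t.
\]
On the other hand,
\[
\sum_{x_0}\lambda(x_0)\ll q_1+X^\eps m^{d+1}\sum_{1\le y<Z}\bigl((dy,q')+q'/Z\bigr)\ll X^{2\eps}m^{d+1}q_1.
\]
H\"older's inequality now gives \eqref{e21}.
\end{proof}

\begin{lemma}\label{l23}
Let $m\le X^{r/k}$ and $\delta\ge X^{1/\sqrt k-\sigma(r)/2}$. Suppose that $|c_x|\le1$, and that $c_x=0$ unless $(x,m)=1$. Then the number $J$ of residues $j$ modulo $m^k$ with
\[
\Bigl|\sum_{x\le X}c_xe(jx^k/m^k)\Bigr|\ge\delta X
\]
is $O(X^\eps\delta^{-2})$.
\end{lemma}

\begin{proof}
By Cauchy's inequality there are unimodular $\zeta_j$, indexed by these residues, with
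\[
J^2\delta^2X\le\sum_{j,j'}\zeta_j\overline{\zeta_{j'}}\sum_{x\le X,\ (x,m)=1}e((j-j')x^k/m^k).
\]
Suppose that $q\mid m^k$ and $q\le X$. Each residue modulo $q$ is represented $O(X^{1+\eps}/q)$ times by $x^k$. Parseval's identity modulo $q$, applied in each class of $j$ modulo $m^k/q$, shows that the pairs with $j\equiv j'\pmod{m^k/q}$ contribute $O(X^{1+\eps}J)$. By M\"obius inversion and the divisor bound, the same estimate holds for the total contribution of the pairs for which $(j-j')/m^k$ has reduced denominator at most $X$. By Lemma \ref{l22} the other pairs contribute $O(J^2\delta^2X^{1-1/\sqrt k})$, which may be absorbed on the left when $X$ is large.
\end{proof}

\begin{lemma}\label{l24}
If $s\ge2k$ is even and $\Delta$ is admissible for $s$, then
\[
\Delta'=\max\{(1-r/k)\Delta,\ \Delta-\sigma(r)+3/\sqrt k\}
\]
is admissible for $s+2$.
\end{lemma}

\begin{proof}
We suppress $R$ in the notation. Fix a small $\eps>0$, and put $\lambda=s+2-k+\Delta'+(k+8)\eps$. We shall show that, if $\eta$ is small, $R\le X^\eta$ and $X$ is large, then
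\begin{equation}\label{e22}
U_{s+2}(X)\ll X^\lambda+X^{(s+2)\eps/4}\sum_{X^\eps<d\le X}U_{s+2}(X/d).
\end{equation}
Since $\lambda\ge(s+2)/2+1$, induction on $X$ then gives $U_{s+2}(X)\ll R^{k/\eta}X^\lambda$ for all $X\ge1$ and $R\ge2$, the cases with $X$ bounded or $R>X^\eta$ being trivial. The lemma follows from this.

Write $f(\alpha)=f(\alpha;X)$ and $2z=\sigma(r)-3/\sqrt k$. The $\alpha$ with $|f(\alpha)|\le X^{1-z}$ contribute at most $X^{2-2z}U_s(X)\ll X^\lambda$ to $U_{s+2}(X)$. Those with $|f(\alpha)|\le X^{\eps/4}|f(d^k\alpha;X/d)|$ for some $d>X^\eps$ are accounted for by the last term of \eqref{e22}. Let $\mathfrak B$ be the set of remaining $\alpha\in[0,1)$.

Take $m\in\mathscr A(X^{r/k},R)$, and let $f^*$ be the sum $f$ restricted to integers coprime to $m$. Then
\[
f(\alpha)=\sum_gf^*(g^k\alpha;X/g),\qquad f^*(\beta;Y)=\sum_{d\mid m}\mu(d)f(d^k\beta;Y/d),
\]
where $g\le X$ runs over the integers composed of primes dividing $m$. There are $O(X^{\eps/8})$ pairs $(g,d)$. For $\alpha\in\mathfrak B$, the terms with $g>X^\eps$ thus contribute at most $|f(\alpha)|/2$. Hence $|f^*(g^k\alpha;X/g)|\ge X^{-\eps}|f(\alpha)|$ for some $g\le X^\eps$. Multiplication by $g^k$ maps a fibre of $\alpha\mapsto m^k\alpha$ into another such fibre, with multiplicity at most $g^k$. Lemma \ref{l23} and a dyadic dissection therefore give, for every $\beta$,
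\begin{equation}\label{e23}
\sum_{\alpha\in\mathfrak B,\ m^k\alpha\equiv\beta\ (\mathrm{mod}\ 1)}|f(\alpha)|^2\ll X^{2+(k+5)\eps}.
\end{equation}

Put $Y=X^{r/k}/R$. Every $x\in\mathscr A(X,R)$ exceeding $Y$ has a divisor $m\in(Y,YR]$. Thus $f(\alpha)=\sum_mG_m(m^k\alpha)+O(Y)$, where $G_m$ is a subsum of $f(\,\cdot\,;X/m)$. As $s$ is even, $\int_0^1|G_m|^s\le U_s(X/m)$. By H\"older's inequality and \eqref{e23},
\[
\int_{\mathfrak B}|f(\alpha)|^{s+2}\dd\alpha\ll(YR)^{s-1}\sum_{Y<m\le YR}m^{-k}X^{2+(k+5)\eps}U_s(X/m)\ll X^\lambda,
\]
and \eqref{e22} follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t21}]
By \cite[Theorem 2.1]{W93}, the exponent $k\psi$ is admissible for even $s\ge4$ when $\psi+\log\psi=1-s/k$. Hence $k/12$ is admissible for the least even $s\ge k(11/12+\log12)$. Define the non-decreasing function
\[
\omega(\psi)=\max_{2\le r\le\log^2k}\min\{r\psi,\sigma(r)\}.
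\]
By Lemma \ref{l24}, two further variables reduce an admissible exponent $k\psi$ by $(1+o(1))\omega(\psi)$, where $o(1)\to0$ as $k\to\infty$. Thus $1/k$ is admissible for some even $s\ge2k$ with
\[
\frac sk\le\frac{11}{12}+\log12+(2+o(1))\int_{k^{-2}}^{1/12}\frac{\dd\psi}{\omega(\psi)}+o(1).
\]
Put $\psi_d=1/(d^2(d+1))$ and $D=\lfloor\log^2k\rfloor$. For $\psi\le\psi_D$ we have $\omega(\psi)\ge D\psi$, and so this range contributes $o(1)$. For $2\le d<D$ and $\psi_{d+1}\le\psi\le\psi_d$, the choices $r=(d+1)/(1+d(d+1)\psi)$ and $r=d+1$ give
\[
\frac1{\omega(\psi)}\le\min\Bigl\{d+\frac1{(d+1)\psi},\ (d+1)(d+2)\Bigr\}.
\]
The integral of the right hand side over this range is
\[
\frac1{d(d+1)}+\frac1{d+1}\log\Bigl(1+\frac2d+\frac2{d^2}\Bigr).
\]
It follows that
\[
\frac sk\le\frac{23}{12}+\log12+\sum_{d\ge2}\frac2{d+1}\log\Bigl(1+\frac2d+\frac2{d^2}\Bigr)+o(1).
\]
The terms with $d\le6$ have sum less than $1.3476$. Since the logarithm is at most $2/d$, the others have sum at most $4/7$. Hence $s/k\le6.3207+o(1)$.
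\end{proof}

\section{The structure of a large smooth Weyl sum}
Fix a large integer $n$, independent of $k$, and put $M=P^{1/(n+2)}$. We take $P$ large and $\eta$ small in terms of $k$, and suppose that $R\le P^\eta$. From now on, $o(1)$ denotes a quantity bounded in modulus by a function of $k$ and $n$ that tends to zero as $k\to\infty$. In particular, constants depending on $k$, powers $R^{O_k(1)}$, and divisor functions of integers of size $P^{O_k(1)}$ are all $M^{o(1)}$. We say that one quantity is \emph{nearly determined} by others if, once they are given, it has at most $M^{o(1)}$ possible values.

Write $[n]=\{1,\dots,n\}$. For a tuple $\bx$ and $S\subseteq[n]$, put $\bx_S=(x_i)_{i\in S}$ and $S^c=[n]\setminus S$. The product of the entries of a tuple $\bv$ is denoted by $\pr\bv$.

Consider a real number $\beta$, a number $\xi=M^{-(2+o(1))k}$, and numbers $M_1,\dots,M_n\le M$. Consider also a set $\G$ of $M^{n-o(1)}$ integer $n$-tuples $\bx$ with $M^{1-o(1)}\le x_i\le M_i$. For each $S\subseteq[n]$, put
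\[
\xi_S=\xi\prod_{i\notin S}M_i^{-k},
\]
and divide $[0,1)$ into $\lceil1/\xi_S\rceil$ equal half-open arcs. Let $C_S=C_S(\bx_S)$ be the arc containing $\beta\pr{\bx_S}^k$ modulo $1$, and write $C=C_{[n]}$. We call these data a \emph{configuration} if the following conditions hold for $\bx\in\G$.
\begin{enumerate}
\item[(A)] Each $x_i$ is a squarefree product of primes from a set $\mathcal P_i$, and the sets $\mathcal P_i$ are disjoint.
\item[(B)] For each $S$, the arc $C_S(\bx_S)$ is nearly determined by $C(\bx)$ and $\bx_{S^c}$.
\item[(C)] One has $\|q\beta\pr\bx^k\|>M^{-3k/2}$ for $1\le q\le M^{3n}$.
\end{enumerate}
Condition (B) is a cancellation law, and it rests on the following elementary observation.

\begin{lemma}\label{l31}
For $i$ in a finite set, let $a_i$ and $a_i^*$ be coprime natural numbers not exceeding $M$. Suppose that $\zeta<\frac12M^{-k}$, and that $\|\theta\prod c_i^k\|\le\zeta$ for every choice of $c_i\in\{a_i,a_i^*\}$. Then $\|\theta\|\le\zeta\prod a_i^{-k}$.
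\end{lemma}

\begin{proof}
By induction it suffices to treat a single pair $a,a^*$. Let $b$ and $b^*$ be the integers nearest to $\theta a^k$ and $\theta(a^*)^k$. Then $|b(a^*)^k-b^*a^k|\le2\zeta M^k<1$. Hence $a^k\mid b$, and the conclusion follows.
\end{proof}

\begin{lemma}\label{l32}
Let $s$ be as in Theorem \ref{t3}, and put $\rho=0.822/s$. Suppose that $\alpha\in\mathfrak m(P^{k/6})$ and $|f(\alpha;P,R)|\ge P^{1-\rho}$. Then there is a configuration in which $C(\bx)$ takes at most $P^{0.822+o(1)}$ values.
\end{lemma}

\begin{proof}
We begin by factorising the variable of summation. Write it as $dx$, with $d$ squarefull, and with $x$ squarefree and coprime to $d$. The sum of $d^{-2/3}$ over squarefull $d$ converges. For some $d$, therefore, the sum over $x$ has modulus $\gg P^{1-\rho}d^{-2/3}$. This forces $d\ll P^{3\rho}=M^{o(1)}$, and we may discard the terms with $x\le M^n$.

Put $\ell=\lceil k/\log^2k\rceil$. List the prime factors of $x$ in decreasing order. Split off $w_1,\dots,w_{n\ell}$ in turn, each being the shortest initial product of the remaining primes that exceeds $M^{1/\ell}/R$. Then $w_a\le M^{1/\ell}$ and $x=u\pr\bw$, where
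\[
u\le V=M^2R^{n\ell}/d=M^{2+o(1)}.
\]
Fix the least prime factor of each $w_a$, and fix an interval $(W_a/2,W_a]$ containing $w_a$, with $W_a\le M^{1/\ell}$. This involves $O((R\log P)^{n\ell})$ choices. The variables $u,w_1,\dots,w_{n\ell}$ now run over sets built from disjoint sets of primes, and are linked only by the condition $M^n<x\le P/d$. We remove this condition by completing the sum over $u$.

We obtain a sum $F(\theta)=\sum_{u\in\mathscr A(V,R)}c_ue(\theta u^k)$, with $|c_u|\le1$ and with support coprime to every $w_a$, such that
\[
\sum_{\bw}|F(\beta_0\pr\bw^k)|\ge2\delta M^nV,\qquad\text{where}\quad\beta_0=\alpha d^k,\quad\delta=P^{-\rho-1/k^2}.
\]
Hence the set $\G_0$ of tuples $\bw$ with $|F(\beta_0\pr\bw^k)|\ge\delta V$ has at least $\delta M^n$ elements. Observe that $\delta^\ell=M^{-o(1)}$.

Take $\xi=\delta^2V^{-k}$, and let $C(\bw)$ be the corresponding arc containing $\beta_0\pr\bw^k$. For $\bw\in\G_0$, one has $|F|\ge\delta V/2$ within distance $2^k\xi$ of this point. Since $s$ is even,
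\[
\int_0^1|F(\theta)|^s\dd\theta\le U_s(V,R)\ll V^{s-k+1/k+\eps}.
\]
The number of arcs $C(\bw)$ with $\bw\in\G_0$ is therefore $\ll\delta^{-s-2}V^{1/k+\eps}=P^{0.822+o(1)}$.

Next suppose that $\bw,\bw'\in\G_0$ differ only in one entry, where they take the values $w$ and $w'$. If $\theta$ is the left endpoint of $C(\bw)$, then $\beta_0\pr{\bw'}^k$ lies within $2^k\xi$ of $\theta(w'/w)^k+j/w^k$ for some integer $j$. At the latter point one has $|F|\ge\delta V/2$. Apply Lemma \ref{l23} with $X=V$, $m=w$ and $r=\log^2k$. It shows that, given $C(\bw)$, $w$ and $w'$, there are at most $\delta^{-3}$ possibilities for $C(\bw')$.

Group the entries of $\bw$ into $n$ blocks of length $\ell$. Let $x_i$ be the product of the entries in block $i$, and let $M_i$ be the product of the corresponding $W_a$. Thus $2^{-\ell}M_i<x_i\le M_i$. Since $\bx$ determines $\bw$, we may identify the two.

Repeatedly delete from $\G_0$ all points on any line, parallel to one of the $n\ell$ axes, that contains fewer than $\delta M^{1/\ell}/(2n\ell)$ surviving points. At least $\delta M^n/2$ points remain. For each of them, there are at least $(\delta/(2n\ell))^{n\ell}M^n$ tuples $\bw^\dagger$ with the following property: in any one block, we may replace the entries successively by those of $\bw^\dagger$ without leaving $\G_0$. By averaging, a single $\bw^\dagger$ serves for a set $\G_1$ of $M^{n-o(1)}$ points. Two points of $\G_1$ that differ only in block $i$ are joined, by way of $\bw^\dagger$, by $2\ell$ changes of one entry. As $\delta^{-6\ell}=M^{o(1)}$, we conclude that for such points $\bx$ and $\bx'$,
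\begin{equation}\label{e31}
C(\bx')\text{ is nearly determined by }C(\bx),\ x_i\text{ and }x_i'.
\end{equation}

Split $\G_1$ in two according to whether or not (C) holds with $\beta_0$ in place of $\beta$, and let $\mathcal H$ be the larger part. A \emph{hybrid} of $\bx$ and $\bx^*$ is a tuple whose $i$-th entry is $x_i$ or $x_i^*$ for each $i$. By $n$ applications of Cauchy's inequality, there are $M^{2n-o(1)}$ pairs $(\bx,\bx^*)$ all of whose hybrids lie in $\mathcal H$. Only $O(M^{2n}/D)$ pairs have $(x_i,x_i^*)>D$ for some $i$. We may therefore fix $\bx^*$ and integers $d_i=M^{o(1)}$ so that $M^{n-o(1)}$ points $\bx$ have all their hybrids with $\bx^*$ in $\mathcal H$, and satisfy $(x_i,x_i^*)=d_i$ for all $i$.

Divide $x_i$, $x_i^*$ and $M_i$ by $d_i$, and put $\beta=\beta_0(d_1\cdots d_n)^k$. Let $\G$ be the resulting set of points $\bx$. The arcs $C(\bx)$ are unchanged, condition (A) holds, and now $(x_i,x_i^*)=1$.

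Suppose that (C) fails on $\mathcal H$. Take $\bx\in\G$, and let $q\le M^{3n2^n}$ be the product of the offending integers for the $2^n$ hybrids. Lemma \ref{l31} gives
\[
\|q\beta\|\le M^{-(n+3/2-o(1))k}=P^{-k}M^{(1/2+o(1))k}.
\]
Since $q\beta$ is $\alpha$ multiplied by an integer of size $M^{o(1)k}$, this places $\alpha$ in $\mathfrak M(P^{k/6})$, contrary to hypothesis. Thus (C) holds.

Finally, let $S$, $C(\bx)$ and $\bx_{S^c}$ be given. By \eqref{e31}, the arcs $C$ of all hybrids agreeing with $\bx$ on $S$ are nearly determined. Suppose that $\bx,\tilde\bx\in\G$ agree on $S^c$ and give rise to the same list of arcs. Then Lemma \ref{l31} shows that
\[
\|\beta(\pr{\bx_S}^k-\pr{\tilde\bx_S}^k)\|\le\xi\pr{\bx_{S^c}}^{-k}\ll\xi_S.
\]
This proves (B).
\end{proof}

\section{A lower bound for the number of arcs}
The purpose of this section is to prove the following estimate.

\begin{theorem}\label{t41}
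If $n$ is a sufficiently large constant and $k$ is sufficiently large, then in every configuration the arc $C(\bx)$ takes at least $P^{0.8224}$ values.
\end{theorem}

Let $L$ be a large even integer, let $n$ be large in terms of $L$, and let $k$ be large in terms of $n$. In this section, constants implied by $O_L$ depend only on $L$, and those implied by $O$ are absolute. Shannon entropy $\HH$ and mutual information $\II$ are taken to base $M$. We first record a lemma on walks.

\begin{lemma}\label{l42}
Let $M^{n^2}<q\le M^k$. Let $a$ be a random unit modulo $q$ taking at most $M^{4n}$ values. Let $\by$ be a random tuple, possibly dependent on $a$, of $l\le n$ integers in $[1,M]$ coprime to $q$. If $c\equiv a\pr\by^k\pmod q$, then
\[
\HH(\by\mid a)+\HH(\by\mid c)\le l+4+o(1).
\]
\end{lemma}

\begin{proof}
Form a Markov chain starting from a copy $a_0$ of $a$. Given $a_{i-1}$, sample $\by_i$ from the law of $\by$ conditional on $a=a_{i-1}$, and put $c_i=a_{i-1}\pr{\by_i}^k$. Then sample $\by_i'$ from the law of $\by$ conditional on $c=c_i$, and put $a_i=c_i\pr{\by_i'}^{-k}$. Each $a_i$ has the law of $a$. Conditional on $a_0$, the list $(\by_i,\by_i')_{i\le n}$ therefore has entropy $n(\HH(\by\mid a)+\HH(\by\mid c))$.

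On the other hand, $a_0$, $a_n$ and the $\by_i$ determine the $k$-th power of $\prod\pr{\by_i'}$ modulo $q$. This product is less than $q$, so it is nearly determined, and hence so are the $\by_i'$. The entropy in question is thus at most $4n+nl+o(1)$.
\end{proof}

Now fix a configuration. If $S\subseteq T$, then $C_T$ is nearly determined by $C_S$ and $\bx_{T\setminus S}$, because $\xi_S\pr{\bx_{T\setminus S}}^k\le\xi_T$. In view of (B), it follows that
\begin{equation}\label{e41}
\text{given $\bx_{S^c}$, any two of the arcs $C_T$ with $T\supseteq S$ nearly determine each other.}
\end{equation}
Let $\G_S=\{\bx_S:\bx\in\G\}$. Classify the points $\bx\in\G$ according to the dyadic sizes of the fibres of the maps $C_S$ on $\G_S$ that contain $\bx_S$. Replace $\G$ by the largest class, which again gives a configuration. We obtain numbers $\phi(S)$ and $h(S)=|S|-\phi(S)$ such that
\begin{equation}\label{e42}
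\text{on $\G_S$, the map $C_S$ has fibres of size at most $M^{\phi(S)}$ and at most $2M^{h(S)}$ values.}
\end{equation}
In particular $C$ takes at least $M^{h([n])-o(1)}$ values.

Let $\bx$ be uniformly distributed on $\G$. Then $\HH(\bx_S\mid\bx_T)=|S|+o(1)$ for disjoint $S$ and $T$. By \eqref{e41} and \eqref{e42},
\begin{equation}\label{e43}
h(S)=\HH(C_S\mid\bx_{S^c})+o(1)=\HH(C\mid\bx_{S^c})+o(1).
\end{equation}
For $E\subseteq T$ we deduce that
\[
h(T)-h(T\setminus E)=|E|-\HH(\bx_E\mid C,\bx_{T^c})+o(1).
\]
Up to $o(1)$, this increment lies in $[0,|E|]$ and is non-increasing in $T$.

Assign each index in $[n]$ independently at random to one of $L$ \emph{parts}. The expected value of $h$ on a union of $t$ parts depends only on $t$, and we denote it by $nh_t$. Moving one index changes $h$ by at most $2$, so the variance is $O(n)$ by the Efron--Stein inequality. We may thus fix a partition in which every union $T$ of $t$ parts satisfies
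\[
|T|=tn/L+O_L(\sqrt n),\qquad h(T)=nh_t+O_L(\sqrt n).
\]
Put $\kappa_t=L(h_t-h_{t-1})$. Up to errors $O_L(n^{-1/2})$, we have $h_0=0$ and $1\ge\kappa_1\ge\dots\ge\kappa_L\ge0$.

Let $t_0$ be the least integer in $[L/\sqrt2,0.9L]$ with $\kappa_{t_0}\le1-1/L$. If there is none, then $h_L\ge0.9-O(1/L)$ and the theorem follows. Otherwise put
\[
\tau=t_0/L,\qquad\mu=\frac{2\tau-1}{2(1-\tau)}.
\]
Then $\mu\le4$. Moreover $\mu(2\tau-1)\ge1-\tau$, with equality when $\tau=1/\sqrt2$. Our goal is the inequality
\begin{equation}\label{e44}
1-h_t\le\mu\kappa_t(2t/L-1)+O(1/L)\qquad(t_0\le t\le L-2).
\end{equation}

Fix such a $t$, and let $S$ be a union of $t$ parts. Write $\bx=(\bv,\by)$, with $\bv=\bx_S$ and $\by=\bx_{S^c}$. Let $\bx'=(\bv',\by)$ be a conditionally independent copy of $\bx$, given $\by$ and $C_S(\bv)$. We call $(\by,\bv,\bv')$ a \emph{sample}, and we note that its law is symmetric in $\bv$ and $\bv'$. By \eqref{e43},
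\begin{equation}\label{e45}
\HH(\bv,\bv'\mid\by)=2|S|-h(S)+o(1).
\end{equation}
Also $\HH(\bv,\bv')\le2|S|-h(S)$ by \eqref{e42}, whence
\begin{equation}\label{e46}
\HH(\by\mid\bv,\bv')=|S^c|+o(1).
\end{equation}

Put $z=\pr\bv^k-\pr{\bv'}^k$. There is an integer $b$ with $|\beta z-b|\le\xi_S$. For $i\in S$, put $g_i=(v_i,v_i')$ and $m_i=v_i/g_i$. By (A), the integer $m_i$ is coprime to $g_i\pr{\bx'}$. We define the residue $j_i$ by
\[
j_i\pr{\bv'}^k\equiv b\pmod{m_i^k}.
\]
The plan is to show that the $j_i$ carry little entropy, while enough of them nearly determine the sample.

Let $\mathcal B$ be the family of subsets of $S$ that are unions of $L-t_0$ parts. For $B\in\mathcal B$, put
\[
W_{i,B}=(\by,v_i,g_i,\bv'_{S\setminus B}).
\]

\begin{lemma}\label{l43}
Let $i\in S$ and $B\in\mathcal B$. Take two samples that are conditionally independent given $W_{i,B}$, and let $q$ be the reduced denominator of $(j_i^{(1)}-j_i^{(2)})/m_i^k$. Then $q>M^{n^2}$ with probability $O_L(1/n)$.
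\end{lemma}

\begin{proof}
Drop the subscript $i$ from $g$, $m$ and $j$, and write $W=W_{i,B}$ and $T=S\setminus B$. The two samples share the point $\bw=(\bv_T',\by)\in\G_{B^c}$. Put
\[
Z=(v_i,g,\bv_B'^{(1)},\bv_B'^{(2)},q).
\]
Define units $a$ and $c$ modulo $q$ by
\[
a/q\equiv(j^{(1)}-j^{(2)})\pr{\bv_T'}^k/m^k\pmod1,\qquad c\equiv a\pr\by^k\pmod q.
\]
Both $a$ and $Z$ are functions of $\Theta=(\bv^{(1)},\bv'^{(1)},\bv^{(2)},\bv'^{(2)})$, which takes at most $M^{4n}$ values.

We first show that $c$ is nearly determined by $Z$ and $C_{B^c}(\bw)$. Write $\beta\pr\bw^k=N+\theta$, with $N\in\mathbb Z$ and $0\le\theta<1$. For either sample, put $A=\pr{\bv_B'}$ and $N'=N+j\pr\bw^k$. Multiplying the inequality $|\beta z-b|\le\xi_S$ by $\pr\by^k/m^k$ gives
\[
\Bigl\|g^k\beta\pr{\bx_{[n]\setminus\{i\}}}^k-\frac{(\theta+N')A^k}{m^k}\Bigr\|\le\frac\xi{m^k}.
\]
The arc $C_{[n]\setminus\{i\}}$ of $\bx$ locates the first term, modulo $1$, to within $\xi/m^k$. The arc $C_{B^c}(\bw)$ locates $\theta A^k/m^k$ to the same accuracy. As $(A,m)=1$, these two arcs and $Z$ determine $N'$ modulo $m^k$.

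Now $C_{B^c}(\bw)$ and $Z$ nearly determine $C(\bx')$, and hence also $C(\bx)$. Since $Z$ includes $v_i$, it follows from (B) that they nearly determine the arc $C_{[n]\setminus\{i\}}$ of $\bx$. Thus $N'$ is nearly determined modulo $m^k$ for each sample. The difference of the two values of $N'$ is $(j^{(1)}-j^{(2)})\pr\bw^k$, and this determines $c$.

For a value $\zeta$ of $Z$, introduce the non-negative quantities
\[
D_1(\zeta)=|B^c|-\HH(\bw\mid Z=\zeta),\qquad D_2(\zeta)=|S^c|-\HH(\by\mid a,Z=\zeta).
\]
Since $g$ and $q$ are nearly determined by $v_i$, we have $\HH(Z)\le1+2|B|+o(1)$. By conditional independence,
\[
\HH(\bw,Z)\ge2\HH(W,\bv_B')-\HH(W)\ge2n-|B^c|-1-o(1).
\]
Hence $\mathbb ED_1\le2+o(1)$. Next, let $W'$ be $W$ with $\by$ omitted. Then
\[
\HH(\by,\Theta)=2\HH(\by,\bv,\bv')-\HH(W),\qquad\HH(\Theta)\le2\HH(\bv,\bv')-\HH(W').
\]
Subtracting and using \eqref{e46} gives $\HH(\by\mid\Theta)\ge|S^c|-o(1)$. Hence $\mathbb ED_2=o(1)$.

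Now condition throughout on $Z=\zeta$. By \eqref{e41}, applied to the point $\bx'$ of the first sample, $C_T(\bv_T')$ is nearly determined by $\by$ and $C_{B^c}(\bw)$. Using \eqref{e42}, we find that
\begin{align*}
\HH(\by\mid c)&\ge\HH(\by\mid C_{B^c})-o(1)\\
&=\HH(\bw\mid C_{B^c})-\HH(\bv_T'\mid\by,C_{B^c})-o(1)\\
&\ge\phi(B^c)-D_1(\zeta)-\phi(T)-o(1).
\end{align*}
If $q>M^{n^2}$, then Lemma \ref{l42} yields
\[
D_1(\zeta)+D_2(\zeta)\ge\phi(B^c)-\phi(T)-5.
\]
The set $B^c$ comprises $t_0$ parts, and $T$ comprises fewer. Since $\kappa_{t_0}\le1-1/L$, the right hand side is at least $n/L^2-O_L(\sqrt n)$. The lemma now follows from Markov's inequality.
\end{proof}

We use this lemma to extract the stable part of $j_i$. Call a sample \emph{good at $i$} if the following holds for every $B\in\mathcal B$. Given this sample, the denominator $q$ in Lemma \ref{l43} is at most $M^{n^2}$ with conditional probability at least $1/2$. A sample fails to be good at $i$ with probability $O_L(1/n)$.

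Let $d_i$ be the number of divisors of $m_i^k$. For a sample good at $i$, and each $B\in\mathcal B$, choose a divisor $q_B\le M^{n^2}$ of $m_i^k$ such that the class of $j_i$ modulo $m_i^k/q_B$ has probability at least $1/(2d_i)$ given $W_{i,B}$. Let $q_i$ be the greatest common divisor of the numbers $m_i^k/q_B$. Then
\begin{equation}\label{e47}
g_i^kq_i\ge v_i^kM^{-2^Ln^2}=M^{(1-o(1))k}.
\end{equation}
For other samples put $q_i=1$. Define $J_i=(q_i,\,j_i\bmod q_i)$. Given $W_{i,B}$, this has at most $2d_i^2$ possible values, and so
\begin{equation}\label{e48}
\HH(J_i\mid W_{i,B})=o(1)\qquad(B\in\mathcal B).
\end{equation}
Define $J_i'$ in the same way, with $\bv$ and $\bv'$ interchanged.

Put $\gamma_i=\mathbb E\log_Mg_i$ and $D_i=|S|-\gamma_i-\HH(\bv'\mid\by,v_i,g_i)$. Then $D_i\ge0$, because $g_i\mid v_i'$. Also $D_i+\gamma_i=\II(\bv';v_i\mid\by)+o(1)$. For a part $E\subseteq S$, the near independence of the $v_i$ and the definition of $\bv'$ give
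\[
\sum_{i\in E}(D_i+\gamma_i)\le\II(\bv';\bv_E\mid\by)+o(1)\le\II(C_S;\bv_E\mid\by)+o(1).
\]
By \eqref{e41} and \eqref{e43}, the right hand side is $h(S)-h(S\setminus E)+o(1)$. Thus
\begin{equation}\label{e49}
\sum_{i\in E}(D_i+\gamma_i)\le\kappa_tn/L+O_L(\sqrt n).
\end{equation}

Put $\nu=t-L/2+1$, so that $2\nu\le t$. Select the $2\nu$ parts $E\subseteq S$ for which $\sum_{i\in E}\gamma_i$ is largest. Divide them into two sets $S_1$ and $S_2$, each a union of $\nu$ parts. Let $\Xi$ be the list consisting of $\by$, $\bv_{S_1}$ and $\bv'_{S_2}$, together with $g_i$ $(i\in S)$, $J_i$ $(i\in S_1)$ and $J_i'$ $(i\in S_2)$.

\begin{lemma}\label{l44}
One has $\HH(\Xi\mid\by)\le2\nu(1+\mu\kappa_t)n/L+O_L(\sqrt n)$.
\end{lemma}

\begin{proof}
Let $i\in S_1$, and put $T=S\setminus S_2$ and $Z=(\by,v_i,g_i,\bv'_{S_2})$. For $T'\subseteq T$, let $w(T')=|T'|-\gamma_i$ if $i\in T'$, and let $w(T')=|T'|$ otherwise. Then $\HH(\bv'_{T'}\mid Z)\le w(T')$. For $B\in\mathcal B$ with $B\subseteq T$, it follows from \eqref{e48} that
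\[
\HH(J_i\mid Z)+\HH(\bv'_{T\setminus B}\mid J_i,Z)\le w(T\setminus B)+o(1).
\]
Each index of $T$ lies in a proportion $\pi=(L-t_0)/(L/2-1)$ of these sets $B$. Averaging over $B$ and applying Shearer's inequality \cite{CGFS}, we obtain
\[
\HH(J_i\mid Z)+(1-\pi)\HH(\bv'_T\mid J_i,Z)\le(1-\pi)w(T)+o(1).
\]
On the other hand,
\[
\HH(J_i\mid Z)+\HH(\bv'_T\mid J_i,Z)\ge\HH(\bv'_T\mid Z)\ge w(T)-D_i.
\]
As $(1-\pi)/\pi\le\mu$, these bounds give $\HH(J_i\mid Z)\le\mu D_i+o(1)$. The symmetric bound holds for $J_i'$ when $i\in S_2$.

For $i\in S_1\cup S_2$, the integer $g_i$ is nearly determined by $\bv_{S_1}$ and $\bv'_{S_2}$. For the other $i\in S$, a dyadic dissection shows that $\HH(g_i)\le\gamma_i+o(1)$. Let $\gamma\ge0$ be the least value of $\sum_{i\in E}\gamma_i$ among the selected parts. By \eqref{e49},
\[
\HH(\Xi\mid\by)\le2\nu n/L+2\nu\mu(\kappa_tn/L-\gamma)+(t-2\nu)\gamma+O_L(\sqrt n).
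\]
Finally, $t-2\nu\le L(1-\tau)\le\mu L(2\tau-1)\le2\nu\mu$, so the terms involving $\gamma$ may be dropped.
\end{proof}

\begin{lemma}\label{l45}
One has $\HH(\bv,\bv'\mid\Xi)=O_L(\sqrt n)$.
\end{lemma}

\begin{proof}
For $i\in S_2$, let $q_i$ now denote the modulus occurring in $J_i'$. Put $\Pi=\prod_{i\in S_1\cup S_2}g_i^kq_i$, which is a function of $\Xi$. The expected number of indices at which \eqref{e47} fails is $O_L(1)$. Also $|S_1|+|S_2|=2|S|-n+2n/L+O_L(\sqrt n)$. Outside an event of probability $O_L(n^{-1/2})$, we therefore have
\begin{equation}\label{e410}
\Pi>M^{k(2|S|-n)}.
\end{equation}
The exceptional event contributes $O_L(\sqrt n)$ to the entropy. It remains to show that a value of $\Xi$ satisfying \eqref{e410} nearly determines $(\bv,\bv')$.

Consider two samples with this value of $\Xi$, and write $(z_1,b_1)$ and $(z_2,b_2)$ for their pairs $(z,b)$. For $i\in S_1$, both satisfy $g_i^k\mid z$ and $b\equiv-j_iz\pmod{q_i}$, with the same residue $j_i$ modulo $q_i$. The corresponding statements hold for $i\in S_2$. All these moduli are pairwise coprime, and hence $\Pi\mid z_1b_2-z_2b_1$. However,
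\[
|z_1b_2-z_2b_1|\le2M^{k|S|}\xi_S<M^{k(2|S|-n)}.
\]
Thus $z_1b_2=z_2b_1$.

If $z=0$, then $\bv=\bv'=(g_i)_{i\in S}$. All the other samples with the given $\Xi$ have a common value of $b/z$, say $a/q$ in lowest terms. Put $G=\prod_{i\in S}g_i$ and $q'=q/(q,G^k)$. Since $G\mid\pr\bx$ and $|z|\ge\pr\bv^{k-1}$, we have
\[
\|q'\beta\pr\bx^k\|\le q'\pr\bx^k\xi_S/|z|\le q'M^n\xi.
\]
Condition (C) now forces $q'>M^{3n}$.

The integers $u=\pr\bv/G$ and $u'=\pr{\bv'}/G$ are coprime, and $q'\mid u^k-(u')^k$. Hence $u/u'$ is one of the $M^{o(1)}$ $k$-th roots of unity modulo $q'$. As $u,u'\le M^n$, each root arises from at most one pair $(u,u')$. By (A), this pair and $G$ determine $(\bv,\bv')$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t41}]
By \eqref{e45} and Lemmata \ref{l44} and \ref{l45},
\[
2t/L-h_t\le(2t/L-1+2/L)(1+\mu\kappa_t)+O_L(n^{-1/2}),
\]
which gives \eqref{e44}.

We claim that $h_{t_0}\ge\tau-O(1/L)$. If $t_0=\lceil L/\sqrt2\rceil$, this follows from \eqref{e44} with $t=t_0$, since then $\mu(2\tau-1)=1-\tau+O(1/L)$. Otherwise $\kappa_{t_0-1}>1-1/L$, and the claim follows from the monotonicity of $\kappa_t$.

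Since $\kappa_t=L(h_t-h_{t-1})$, the inequality \eqref{e44} implies that
\[
\Bigl(1+\frac1{\mu(2t-L)}\Bigr)(1-h_t)\le1-h_{t-1}+O(L^{-2}).
\]
Iterating for $t_0<t\le L-2$, we obtain
\[
1-h_L\le(1-\tau)(2\tau-1)^{1/(2\mu)}+O(1/L)=\Phi(2\tau-1)+O(1/L),
\]
where $\Phi(u)=\frac12(1-u)u^{(1-u)/(2u)}$. The function $\log\Phi$ is concave on $(0,1)$. Its derivative lies in $(0,0.0135)$ at $u=0.52$, and is negative at $u=0.53$. Since $\Phi(0.52)<0.177475$, it follows that $\Phi(u)<0.1775$ throughout. Thus $h_L\ge0.8225-O(1/L)$.

The arc $C$ takes at least $M^{nh_L-O_L(\sqrt n)}$ values, and $P=M^{n+2}$. The theorem follows on taking first $L$ and then $n$ sufficiently large.
\end{proof}

\section{The proof of Theorems \ref{t1} and \ref{t3}}
\begin{proof}[The proof of Theorem \ref{t3}]
Let $P$ be large. If $\alpha\in\mathfrak m(P^{k/6})$, then $|f(\alpha;P,R)|<P^{1-0.822/s}$, for otherwise Lemma \ref{l32} would contradict Theorem \ref{t41}.

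For the remaining $\alpha$ we use \cite[Lemma 3.1]{BW}, which for even $s>k+1$ reads as follows. Let $1/2<\lambda<1$ and $Y=P^\lambda$, and let $\Delta$ be admissible for $s$. Suppose that $(a,q)=1$, $q\le2(YR)^k$ and $|q\alpha-a|\le\frac12(YR)^{-k}$. Suppose also that either $q>YR$ or $|q\alpha-a|>YP^{-k}$. Then, for $R$ at most a sufficiently small power of $P$,
\[
f(\alpha;P,R)\ll Y^{1+\eps}+P^{1+\eps}\bigl(Y^{-1}(P/Y)^\Delta(1+q(P/Y)^{-k})\bigr)^{1/s}.
\]
Take $\lambda=0.83$ and $\Delta=1/k$. If $\alpha\in\mathfrak M(P^{k/6})\cap\mathfrak m(P^{5/6})$, there are coprime $a,q$ with $q\le P^{k/6}$ and $|q\alpha-a|\le P^{-5k/6}$. Moreover, either $q>P^{5/6}$ or $|q\alpha-a|>P^{5/6-k}$. The hypotheses above are therefore met, and $q\le(P/Y)^k$. We conclude that $f(\alpha;P,R)\ll P^{1-0.829/s}$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
Combine Theorems \ref{t3} and \ref{t21}. With $\rho'=0.822/(6.321k)$, they give
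\begin{equation}\label{e51}
\sup_{\alpha\in\mathfrak m(P^{5/6})}|f(\alpha;P,R)|\ll P^{1-\rho'}.
\end{equation}
Since $\rho'>\rho(k)$ and $\mathfrak n\subseteq\mathfrak m(P^{5/6})$, the theorem follows.
\end{proof}

To see that no exponent larger than $1/k$ is possible, take $R=P^\eta$, and choose $l$ so that $q=2^{kl}$ satisfies $P<q\le2^kP$. For large $P$, every fraction $a/q$ with $a$ odd lies in $\mathfrak n$. The average of $e(ax^k/q)$ over odd $a$ modulo $q$ is $1$ if $2^l\mid x$, and $0$ otherwise. The average of $f(a/q;P,R)$ is therefore $\operatorname{card}\mathscr A(P/2^l,R)\gg P^{1-1/k}$.

\section{The fractional part of $\alpha n^k$}
The deduction of Theorem \ref{t2} follows the standard pattern, as in \cite[\S6]{W95}. Put $H=\lceil N^{\rho(k)}\rceil$, $P=N$ and $R=N^\eta$. Suppose that $\|\alpha n^k\|>1/H$ for $1\le n\le N$.

By \cite[Theorem 2.2]{Bak}, if $\|\theta_i\|\ge1/H$ for $1\le i\le K$, then $\sum_{h\le H}|\sum_{i\le K}e(h\theta_i)|\ge K/6$. Since $\operatorname{card}\mathscr A(N,R)\gg N$, some $h\le H$ satisfies $|f(h\alpha;N,R)|\gg N^{1-\rho(k)}$. When $N$ is large, \eqref{e51} then shows that $h\alpha\in\mathfrak M(N^{5/6})$. Thus there is a natural number $q\le N^{5/6}$ with $\|qh\alpha\|\le N^{5/6-k}$. The integer $n=qh$ does not exceed $N$, and
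\[
\|\alpha n^k\|\le(qh)^{k-1}\|qh\alpha\|\le(HN^{-1/6})^k\le1/H.
\]
This contradiction completes the proof of Theorem \ref{t2}.

\end{document}
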